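\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\begin{flushright}{\bf Q.E.D.}\end{flushright}}
\newcommand{\A}{\mathbb A}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Ov}{{\cal O}_v}
\newcommand{\pv}{\mathfrak p_v}
\newcommand{\cN}{{\cal N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{{\bf Adelic coordinates on Schubert cells, equidistribution on
nilmanifolds, and Manin's conjecture for Schubert varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction and Notation}
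\label{sec_intro}

The coordinates that Lu \cite{lu} introduced on complex Schubert cells
make sense over every local field. This paper uses them to count
rational points.

\bigskip
Let $G/P$ be a flag variety of a split semi-simple group over a number
field $F$. Franke, Manin and Tschinkel \cite{fmt} identified its height
zeta function with an Eisenstein series, and deduced an asymptotic
formula for the number of rational points of bounded height. Their
formula is the model for the conjectures of Batyrev and Manin \cite{bm}
and of Peyre \cite{pe}. Given a big line bundle $L$ on a smooth
projective variety $Z$, let $a$ be the least real number for which
$K_Z+aL$ is pseudo-effective. Let $b$ be the codimension of the smallest
face of the pseudo-effective cone containing this class. For $Z$
rationally connected, the prediction is that, away from an exceptional
set, the number of points of height at most $t$ is asymptotic to
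$c\,t^a(\log t)^{b-1}$. For a singular variety one passes to a
resolution.

\bigskip
For a Schubert variety $X_w\subset G/P$, the height zeta function is
only a part of an Eisenstein series, and it is no longer automorphic.
Bump and Choie \cite{bc} studied these partial sums and continued them
meromorphically for $GL_3$. Choie and Getz \cite{cg} obtained a
continuation in further cases. Thunder \cite{th} estimated the number of
points on Schubert varieties in Grassmannians. Manin's conjecture is
known for $X_w$ when it is a flag variety \cite{fmt}, a toric variety
\cite{bt}, or an equivariant compactification of a vector group
\cite{ct1}; the last class contains the Schubert varieties in
Grassmannians. Shalika and Tschinkel \cite{st} treat compactifications
of a unipotent group to which both left and right translations extend.
Every Schubert variety compactifies a unipotent group, but in general
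only the left translations extend. To the best of my knowledge, the
conjecture has remained open for general Schubert varieties, and for
one-sided compactifications of unipotent groups.

\bigskip
We prove it for all Schubert varieties, all big line bundles and all
adelic metrics.

\bigskip
For instance, let $H$ be the height attached to a weight $\lambda$ that
is ample on $G/P$, and let $\beta_1,\dots,\beta_l$ be the positive roots
that $w$ makes negative. Put $m_j=\la\lambda,\beta_j^\vee\ra$ and
$\kappa_j=1+\la\rho,\beta_j^\vee\ra$. By Theorem \ref{thm_main}, the
open cell $Y\subset X_w$ satisfies
\[
\#\{y\in Y(F):\ H(y)\le t\}\ \sim\ c\,t^a(\log t)^{b-1},
\qquad a=\max_j\frac{\kappa_j}{m_j},
\]
where $c>0$ and $b$ is the size of the set $J$ of indices attaining the
maximum. For the anticanonical height on a smooth Schubert variety, $c$
is Peyre's constant (Corollary \ref{cor_peyre}).

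\bigskip
The proof is carried out in coordinates $z_1,\dots,z_l$ on the adelic
cell $Y(\A)$, obtained as in \cite{lu} by multiplying compact rank one
factors along a reduced word. With $h$ the standard height on the adelic
line and $\xi$ the completed zeta function of $F$, we have the following
formulas.

\begin{itemize}
\item (Theorem \ref{thm_cor}) The invariant measure and the standard
height are
\[
dy=\prod_{j=1}^l h(z_j)^{\kappa_j-2}\,dz_j,
\qquad H(y)=\prod_{j=1}^l h(z_j)^{m_j}.
\]
\item (Theorem \ref{thm_main}) When the adjoint divisor is rigid, the
leading constant for this height is
\[
c=\frac{1}{a\,(b-1)!}\ \prod_{j\in J}\frac{\xi^*}{m_j\,\xi(2)}\
\prod_{j\notin J}\frac{\xi(am_j-\kappa_j+1)}{\xi(am_j-\kappa_j+2)},
\qquad \xi^*=\operatorname{Res}_{s=1}\xi(s).
\]
\end{itemize}

The coordinates are constructed in Section \ref{sec_cor}. They reduce
adelic volumes to one-dimensional integrals. They also describe the
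local ``shells'' on which exactly one $z_j$ has a simple pole.

\bigskip
The coordinates are not algebraic, so they do not count rational points
by themselves. Following Duke, Rudnick and Sarnak \cite{drs}, Eskin and
McMullen \cite{em}, and Gorodnik, Maucourant and Oh \cite{gmo}, we turn
the count into an equidistribution problem, here on an adelic
nilmanifold. Its solution in Section \ref{sec_equi} is the main new
step. A typical adelic point of large height lies in a shell at some
large prime. Averaging over that one shell makes a test function small
in $L^2$, and an induction along a central series shows that this is
enough. The induction is in the spirit of Furstenberg's work on skew
products \cite{fu}. The use of one prime out of many recalls the
argument of Daboussi and K\'atai \cite{ka}, and the $L^2$ estimate uses
the commutator device of Kirillov's theory \cite{ki}.

\bigskip
The counting theorem is deduced in Section \ref{sec_manin}. The Appendix
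extends it to every projective variety on which a unipotent group has an
open orbit.

\bigskip
The following notation is used throughout.

\bigskip
For a place $v$ of $F$, let $|\cdot|_v$ be the module of $F_v$. At a
finite place, $\Ov$, $\pv$ and $q_v$ are the ring of integers, its
maximal ideal, and the size of the residue field. Haar measures on the
$F_v$ are chosen so that each $\Ov$ and the quotient $\A/F$ have volume
$1$. Fix a non-trivial character $\psi=\prod\psi_v$ of $\A/F$. For
almost all $v$, the largest fractional ideal on which $\psi_v$ is
trivial is $\Ov$. We write $\xi(s)=|d_F|^{s/2}\prod_v\zeta_v(s)$, with
the usual gamma factors at infinity. For a finite set $S$ of places, a
subscript $S$ denotes a product over $S$, and a superscript $S$ a
product over the other places.

\bigskip
For a unipotent $F$-group $N$, the space $[N]=N(\A)/N(F)$ is compact,
and we give it the invariant probability measure. If $N'$ is an
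$F$-subgroup, then $N/N'$ is an affine space and $N\to N/N'$ has a
section over $F$. The quotient measure on $N(\A)/N'(\A)$ is the one
defined by an invariant volume form.

\bigskip
Let $G$ be a simply connected Chevalley group with Borel subgroup
$B=TU$, and let $K_v\subset G(F_v)$ be the standard maximal compact
subgroup. Let $\rho$ be the half sum of the positive roots. Fix a
parabolic subgroup $P\supset B$ and a Weyl group element $w\ne1$ that is
shortest in $wW_P$. The cell $Y=Y_w=UwB/B$ maps isomorphically onto the
open cell of $X_w\subset G/P$. We write $Y=U/Q$, where $Q$ is the
stabilizer of the point $o=wB$.

\section{The coordinates $\{z_1,z_2,\dots,z_l\}$ on $Y(F_v)$}
\label{sec_cor}

{\bf The case of $l(w)=1$.} For $z\in F_v$, let $h_v(z)$ be
$\max(1,|z|_v)$, $(1+z^2)^{1/2}$ or $1+z\bar z$, according as $v$ is
finite, real or complex. Put
\[
n(z)=\begin{pmatrix}z&-1\\1&0\end{pmatrix},\qquad
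k(z)=\begin{cases}
(1+z\bar z)^{-1/2}\begin{pmatrix}z&-1\\1&\bar z\end{pmatrix}
 & v\mid\infty,\\[2ex]
n(z) & z\in\Ov,\\[1ex]
\begin{pmatrix}1&0\\1/z&1\end{pmatrix} & v\nmid\infty,\ z\notin\Ov.
\end{cases}
\]
Then $k(z)$ lies in the maximal compact subgroup of $SL_2(F_v)$, its
lower left entry has module $h_v(z)^{-1}$, and
\[
n(z)=k(z)\,r(z),
\]
where $r(z)$ is upper triangular with upper left entry of module
$h_v(z)$. The integral $\int_{F_v}h_v^{-s}dz$ converges for $\re s>1$.
With $h=\prod_vh_v$, direct calculation gives
\begin{equation}
\label{eq_one}
\int_{F_v}h_v^{-s}dz=\frac{\zeta_v(s-1)}{\zeta_v(s)}\quad(v\nmid\infty),
\qquad
\int_{\A}h^{-s}dz=\frac{\xi(s-1)}{\xi(s)}\quad(\re s>2).
\end{equation}

\bigskip
\noindent
{\bf The general case.} Fix a reduced decomposition $w=s_1\cdots s_l$,
where $s_j$ is the reflection in the simple root $\gamma_j$. Set
\[
\beta_j=s_l\cdots s_{j+1}(\gamma_j),\qquad
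\kappa_j=1+\la\rho,\beta_j^\vee\ra .
\]
Let $n_j,k_j,r_j$ be the images of $n,k,r$ under the homomorphism
$SL_2\to G$ attached to $\gamma_j$. The map
\[
(x_1,\dots,x_l)\longmapsto y=n_1(x_1)\cdots n_l(x_l)B
\]
is an isomorphism from affine space onto $Y$. The form
$dy=dx_1\cdots dx_l$ is $U$-invariant, and $T$ scales it by the
character $\rho-w\rho$.

For a dominant weight $\lambda$, let $e_\lambda$ be a highest weight
vector of the corresponding representation, and put
$e(y)=n_1(x_1)\cdots n_l(x_l)e_\lambda$. Let $\|\cdot\|_v$ be the usual
$K_v$-invariant norm, homogeneous for $|\cdot|_v$, with
$\|e_\lambda\|_v=1$. The standard height of $y\in Y(F)$ is
$\prod_v\|e(y)\|_v$.

\begin{thm}
\label{thm_cor}
For every place $v$, the map
\[
F_v^l\longrightarrow Y(F_v):\quad
(z_1,\dots,z_l)\longmapsto k_1(z_1)\cdots k_l(z_l)B
\]
is a homeomorphism. In these coordinates
\begin{equation}
\label{eq_cor}
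dy=\prod_{j=1}^l h_v(z_j)^{\kappa_j-2}\,dz_j,\qquad
\|e(y)\|_v=\prod_{j=1}^l h_v(z_j)^{\la\lambda,\beta_j^\vee\ra}.
\end{equation}
\end{thm}

\begin{rem}
{\em For $F_v=\mathbb C$ this is the content of Theorems 2.1, 2.5 and
2.7 of \cite{lu}. At a finite place the $z_j$ agree with the $x_j$ on
$Y(\Ov)$, so the local coordinates combine into coordinates
$\A^l\to Y(\A)$.}
\end{rem}

\noindent
{\bf Proof of Theorem \ref{thm_cor}.} We use induction on $l$. Let
$w'=s_2\cdots s_l$, so that $\beta_1=w'^{-1}\gamma_1$. Each
$y\in Y(F_v)$ is uniquely $n_1(z)y'$ with $y'\in Y_{w'}(F_v)$, and
$dy=dz\,dy'$. Put $y''=r_1(z)y'$. Since $B(F_v)$ acts on $Y_{w'}(F_v)$,
the pair $(z,y'')$ is another system of coordinates, and $y=k_1(z)y''$.
Moreover
\[
dy''=h_v(z)^{\la\rho-w'\rho,\gamma_1^\vee\ra}dy'
=h_v(z)^{2-\kappa_1}dy',
\]
\[
\|e(y)\|_v=\|r_1(z)e(y')\|_v
=h_v(z)^{\la w'\lambda,\gamma_1^\vee\ra}\|e(y'')\|_v .
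\]
The theorem for $w'$, applied to $y''$, finishes the proof.
\qed

The two formulas in (\ref{eq_cor}) have a geometric meaning on the
Bott--Samelson resolution
\[
Z=P_1\times^BP_2\times^B\cdots\times^BP_l/B\longrightarrow X_w,
\]
where $P_j$ is the minimal parabolic subgroup of $\gamma_j$ (see
\cite{bk}, Chapter 2). The complement of $Y$ in $Z$ is the union of the
$U$-stable divisors $D_j=\{[p_1,\dots,p_l]:p_j\in B\}$. They form a
basis of the Picard group, because $Y$ is an affine space. They span the
effective cone, because a non-zero space of sections contains a
$U$-fixed vector.

The lower left entry on $SL_2$ extends to a function on $P_j$ that
transforms by characters under left and right translation by $B$. It
defines a section $\delta_j$ of ${\cal O}(D_j)$ with divisor $D_j$.
Every point of $Z(F_v)$ has a representative with all $p_i\in K_v$.
Taking the module of the function on such a representative gives a
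continuous metric on ${\cal O}(D_j)$, which at finite places is that of
the integral model. Thus
\[
h_{j,v}(y):=\|\delta_j(y)\|_v^{-1}=h_v(z_j).
\]
The exponents in (\ref{eq_cor}) now express the familiar facts that
$-K_Z=\sum\kappa_jD_j$, and that the line bundle of $\lambda$ pulls back
to $\sum\la\lambda,\beta_j^\vee\ra D_j$.

\bigskip
From now on, $L=\sum m_jD_j$ is any big line bundle on $Z$; this means
that all $m_j>0$. Its invariants are
\[
a=\max_j\frac{\kappa_j}{m_j},\qquad
J=\{j:\kappa_j=am_j\},\qquad b=|J|.
\]
Put $f(t)=t^a(\log t)^{b-1}$. Give $L$ any adelic metric, let
$H_v=\|\prod\delta_j^{m_j}\|_v^{-1}$, and let $H=\prod_vH_v$ on $Y(\A)$.
Fix a finite set $S_0$ of places, containing the infinite ones, outside
of which
\[
H_v=\prod_jh_{j,v}^{m_j}.
\]
At the places in $S_0$, the ratio of the two sides is bounded above and
below. We call the metric {\em standard} if equality holds at all
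places.

\begin{lem}
\label{lem_dist}
Uniformly in $y\in Y(\A)$, the ratio $H(uy)/H(y)$ tends to $1$ as
$u\to1$ in $U(\A)$. It is bounded above and below when $u$ lies in a
compact set.
\end{lem}

\pf The section $\prod\delta_j^{m_j}$ is $U$-invariant. Hence
$H_v(uy)/H_v(y)$ extends to a positive continuous function on
$U(F_v)\times Z(F_v)$. For almost all $v$ it equals $1$ when
$u\in U(\Ov)$. Each $Z(F_v)$ is compact, and the lemma follows.
\qed

For $v\notin S_0$, let
\[
Y_v^\circ=\{y\in Y(F_v):\ h_{j,v}(y)=1\ \text{ for all } j\notin J\}.
\]
These are the points of $Y(F_v)$ that are integral points of
$Z\setminus\bigcup_{j\notin J}D_j$. For a finite set $S\supset S_0$, let
$Y^S$ be the set of $y\in Y(\A^S)$ with all $y_v\in Y_v^\circ$. Put
\[
V(t)=\vol\{y\in Y(\A):H(y)\le t\},\qquad
V^S(t)=\vol\{y\in Y^S:H^S(y)\le t\}.
\]

\begin{prop}
\label{prop_vol}
1) Each $H_v$ is bounded below by a positive constant, and $H_v^{-a}$ is
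integrable on $Y(F_v)$.

2) We have $V(t)\sim c_0f(t)$ and $V^S(t)\sim c_Sf(t)$, with $c_0>0$ and
$c_S>0$. Here
\begin{equation}
\label{eq_c0}
c_0=\frac{1}{a\,(b-1)!}\ \lim_{s\to a^+}\,(s-a)^b\int_{Y(\A)}H^{-s}dy .
\end{equation}

3) As $S$ increases to the set of all places,
$c_S\int_{Y(F_S)}H_S^{-a}dy\to c_0$.
\end{prop}

\pf By Theorem \ref{thm_cor}, the integral $\int_{Y(F_v)}H_v^{-s}dy$
converges when $m_j\re s>\kappa_j-1$ for all $j$. This region contains
the half plane $\re s\ge a$, and 1) follows. Let
\[
E_j^S(s)=\frac{\zeta^S(m_js-\kappa_j+1)}{\zeta^S(m_js-\kappa_j+2)} .
\]
Theorem \ref{thm_cor} and (\ref{eq_one}) give, for $\re s>a$,
\[
\int_{Y^S}(H^S)^{-s}dy=\prod_{j\in J}E_j^S(s),\qquad
\int_{Y(\A)}H^{-s}dy=\int_{Y(F_S)}H_S^{-s}dy\ \prod_{j=1}^lE_j^S(s).
\]
Both functions are meromorphic near $\re s\ge a$, and their only pole
there is at $s=a$, of order $b$.

We apply Delange's Tauberian theorem \cite{de}. It states that if the
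Mellin--Stieltjes transform of a non-decreasing function converges for
$\re s>a>0$ and has these properties, with leading term $C(s-a)^{-b}$,
then the function is asymptotic to $Cf(t)/(a(b-1)!)$. This gives 2).
Finally, the quotient of $c_0$ by the expression in 3) is
$\prod_{j\notin J}E_j^S(a)$, the tail of a convergent Euler product.
\qed

We record a consequence of 1) and 2). If $H'$ is a product of finitely
many $H_v$, then
\begin{equation}
\label{eq_dom}
\frac{V^S(t/H')}{f(t)}\longrightarrow c_SH'^{-a},\qquad
\frac{V^S(t/H')}{f(t)}=O(H'^{-a})\quad\text{uniformly for }t\ge2 .
\end{equation}
This justifies every use of dominated convergence below.

\bigskip
For $j\in J$ and $v\notin S_0$, define the {\em shell}
\[
\Sigma_{j,v}=\{y\in Y(F_v):\ h_{j,v}(y)=q_v,\ \
h_{i,v}(y)=1\text{ for }i\ne j\}\ \subset\ Y_v^\circ .
\]
The function $H_v$ is constant on it. Let
\[
\mu_{j,v}=\int_{\Sigma_{j,v}}H_v^{-a}dy\ \Big/\int_{Y_v^\circ}H_v^{-a}dy .
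\]

\begin{prop}
\label{prop_shell}
For each $j\in J$ there is a set ${\cal P}_j$ of places outside $S_0$
with the following properties.

1) $\sum_{v\in{\cal P}_j}\mu_{j,v}=\infty$.

2) Let $\phi\in F[Y]$ have a pole along $D_j$. For $v\in{\cal P}_j$,
choose $y\in\Sigma_{j,v}$ at random according to the normalized measure
$dy$. Then, uniformly in $\alpha\in F_v$,
\[
{\mathbb P}\big(\phi(y)\in\alpha+\Ov\big)=O(1/q_v),\qquad
{\mathbb E}\,\psi_v(\phi(y))=O(1/q_v).
\]
\end{prop}

\pf Let ${\cal P}_j$ consist of all places outside $S_0$. By Theorem
\ref{thm_cor},
\[
\mu_{j,v}=(q_v-1)\,q_v^{-2}\,(1+1/q_v)^{-b},
\]
which gives 1).

On the shell, $z_i$ is uniform in $\Ov$ for $i\neq j$, the variable
$x=1/z_j$ is uniform in $\pv\setminus\pv^2$, and these variables are
independent. The formulas for $k(z)$ show that they are algebraic
coordinates on an affine space in $Z$. This chart is defined over $F$
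and does not depend on $v$, and its intersection with $Z\setminus Y$ is
$D_j=\{x=0\}$. Writing $z=(z_i)_{i\ne j}$, we therefore have
\begin{equation}
\label{eq_laurent}
\phi=x^{-d}\big(g_0(z)+xg_1(z)+x^2g_2(z)+\cdots\big),
\end{equation}
where $d\ge1$ and the $g_i$ are finitely many polynomials with
$g_0\ne0$.

We may discard finitely many $v$. So assume that the $g_i$ are integral,
that $g_0$ is non-zero modulo $\pv$, that $d$ is a unit, and that
$\psi_v$ has conductor $\Ov$. Then $g_0(z)$ is a unit with probability
$1-O(1/q_v)$. Fix such a $z$.

If $d=1$, then $\phi\equiv g_0(z)/x$ modulo $\Ov$, and this is uniform
on the non-zero classes of $\pv^{-1}/\Ov$. If $d\ge2$, replace $x$ by
$x(1+\epsilon)$ with $\epsilon$ uniform in $\pv^{d-1}$. This preserves
the law of $x$. Modulo $\Ov$, it adds to $\phi$ the quantity
$-d\,g_0(z)x^{-d}\epsilon$, which for fixed $x$ is uniform in
$\pv^{-1}/\Ov$. Both estimates follow in either case.
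\qed

\section{Equidistribution on the nilmanifold $[M]$}
\label{sec_equi}

We first find the subgroup of $U$ along which equidistribution takes
place. Let $R\subset F[Y]$ be the algebra of functions that have no pole
along any $D_j$ with $j\in J$. It is $U$-stable. It is also a proper
subalgebra, since $Y$ is affine and $J$ is not empty. The adjoint
divisor
\[
K_Z+aL=\sum_{j\notin J}(am_j-\kappa_j)D_j
\]
is called {\em rigid} if its Iitaka dimension is zero. This is the same
as saying that $R=F$.

\begin{lem}
\label{lem_M}
There is an $F$-subgroup $M$ with $Q\subset M\subset U$ such that
$R=F[U/M]$. In particular, $M=U$ in the rigid case.
\end{lem}

\pf The algebra $R$ is an increasing union of finite dimensional
$U$-modules $E$. Evaluation at $o$ is a vector in $E^*$, and its
stabilizer contains $Q$. These stabilizers decrease with $E$, so they
are eventually equal to one group $M$. Hence $R\subset F[U/M]$. Orbits
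of unipotent groups on affine varieties are closed \cite{ro}. So for
large $E$ the orbit map $U/M\to E^*$ is a closed embedding, and $E$
generates $F[U/M]$.
\qed

Fix a section $\tau:U/M\to U$ sending the base point to $1$, and regard
it as a map on $Y$. Using a section of $M\to M/Q$, we obtain a morphism
$\sigma:Y\to M$ over $F$ with
\[
y=\tau(y)\,\sigma(y)\,o .
\]
We are free to multiply $\sigma$ on the right by any morphism $Y\to Q$.
The coordinates of $\tau$ belong to $R$, so they are regular on
$Z\setminus\bigcup_{j\notin J}D_j$. Therefore
\begin{equation}
\label{eq_tau}
\tau(Y_v^\circ)\subset U(\Ov)\qquad\text{for almost all }v.
\end{equation}

\begin{lem}
\label{lem_pole}
Let $\chi:M\to\Ga$ be a non-zero homomorphism over $F$. Then $\sigma$
can be chosen so that $\chi\circ\sigma$ has a pole along some $D_j$ with
$j\in J$.
\end{lem}

\pf Suppose that $\chi$ vanishes on $Q$. Then
$\chi(\sigma(m\,o))=\chi(m)$ for $m\in M$. Thus $\chi\circ\sigma$ is not
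constant on $M/Q$, and it does not lie in $R$.

Otherwise, take a one-parameter subgroup $\iota:\Ga\to Q$ with
$\chi\circ\iota=\mathrm{id}$, and a function $\phi\in F[Y]\setminus R$.
Replacing $\sigma$ by $\sigma\cdot(\iota\circ\phi)$ adds $\phi$ to
$\chi\circ\sigma$. So one of the two choices works.
\qed

For $S\supset S_0$ and $t\ge1$, define a probability measure $\nu_t^S$
on $[M]$ by
\[
\nu_t^S(\theta)=\frac1{V^S(t)}\int_{y\in Y^S,\ H^S(y)\le t}\ \int_{[Q]}
\theta(\sigma(y)g)\,dg\,dy .
\]
Here $\sigma(y)\in M(\A)$ has component $1$ at the places in $S$.
Because of the integral over $[Q]$, the measure does not depend on the
choice of $\sigma$.

\begin{thm}
\label{thm_equi}
For every finite set $S\supset S_0$ and every continuous function
$\theta$ on $[M]$,
\[
\lim_{t\to\infty}\nu_t^S(\theta)=\int_{[M]}\theta .
\]
\end{thm}

\begin{rem}
{\em It is important to treat all $S$ at once. The inductive step
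removes a finite set of primes from the product and appeals to the
statement for the larger set $S$.}
\end{rem}

\noindent
{\bf Proof of Theorem \ref{thm_equi}.} Let $N$ be a normal $F$-subgroup
of $M$, and put $\bar M=M/N$. We prove the statement, for all $S$, for
functions $\theta$ that factor through $[\bar M]$. We use induction on
$\dim\bar M$. In dimension zero there is nothing to prove, and the case
$N=1$ is the theorem.

\bigskip
{\em Step 1: reduction to a central character.} Let $C$ be the center of
$\bar M$. By uniform approximation, we may assume that $\theta$ is left
invariant under $\bar M(\Ov)$ for almost all $v$. By Fourier analysis on
the compact abelian group $[C]$, we may also assume that
\[
\theta(c\,m)=\psi(\ell(c))\,\theta(m),\qquad c\in C(\A),
\]
for some linear form $\ell$ on $C$ defined over $F$. If $\ker\ell\ne0$,
then $\theta$ factors through a smaller quotient and induction applies.
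So assume that $\ell$ identifies $C$ with $\Ga$. Then $\theta$ has mean
zero, and we must show that $\nu_t^S(\theta)\to0$.

\bigskip
{\em Step 2: averaging over one shell.} We attach to $\bar M$ a non-zero
homomorphism $\chi:\bar M\to\Ga$. If $\bar M=C$, take $\chi=\ell$. If
not, let $\eta_0$ be the vector in the Lie algebra of $C$ with
$\ell(\exp\eta_0)=1$. Choose a rational vector $\eta_1$ in the Lie
algebra of $\bar M$ that is central modulo $\eta_0$ but is not central.
Define $\chi$ by
\[
\operatorname{Ad}(m)\eta_1=\eta_1+\chi(m)\eta_0 .
\]
Choose $\sigma$ and $j\in J$ for this $\chi$ as in Lemma \ref{lem_pole},
and put $\phi=\chi\circ\sigma$. For $v\in{\cal P}_j$ and
$y\in\Sigma_{j,v}$, set
\[
\theta_y(m)=\theta(\sigma(y)m),\qquad
A_v\theta=\frac1{\vol\Sigma_{j,v}}\int_{\Sigma_{j,v}}\theta_y\,dy .
\]
We claim that
\begin{equation}
\label{eq_L2}
\|A_v\theta\|_{L^2}=O(q_v^{-1/2}).
\end{equation}

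If $\bar M=C$, then $A_v\theta={\mathbb E}\,\psi_v(\phi(y))\cdot\theta$,
and the claim follows from Proposition \ref{prop_shell}.

In the other case, let $v$ be so large that $\psi_v$ has conductor $\Ov$
and $\theta$ is invariant under $\exp(\Ov\eta_1)$. For $\alpha\in\Ov$,
\[
\theta_y(\exp(\alpha\eta_1)m)
=\theta\big(\exp(\alpha\eta_1)\exp(\alpha\phi(y)\eta_0)\,\sigma(y)m\big)
=\psi_v(\alpha\phi(y))\,\theta_y(m).
\]
So $\theta_y$ is an eigenfunction of the group $\exp(\Ov\eta_1)$, which
acts unitarily on $L^2([\bar M])$. It follows that $\theta_y$ and
$\theta_{y'}$ are orthogonal unless $\phi(y)-\phi(y')\in\Ov$. For
independent $y$ and $y'$, this event has probability $O(1/q_v)$ by
Proposition \ref{prop_shell}. Expanding $\|A_v\theta\|_{L^2}^2$ now
gives (\ref{eq_L2}).

The function $A_v\theta$ is continuous and has the same central
character as $\theta$. Hence $|A_v\theta|$ factors through
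$[\bar M/C]$, and the induction hypothesis applies to it and to its left
translates.

\bigskip
{\em Step 3: most points lie in some shell.} Let $\varepsilon>0$. By
(\ref{eq_L2}) and Proposition \ref{prop_shell}, there is a finite set
$\Pi\subset{\cal P}_j\setminus S$ such that
\[
\|A_v\theta\|_{L^2}\le\varepsilon\quad(v\in\Pi),\qquad
\prod_{v\in\Pi}(1-\mu_{j,v})\le\varepsilon .
\]
Put $S'=S\cup\Pi$ and $Y_\Pi^\circ=\prod_{v\in\Pi}Y_v^\circ$. Since
$Y^S=Y_\Pi^\circ\times Y^{S'}$,
\begin{equation}
\label{eq_split}
V^S(t)\,\nu_t^S(\theta)=\int_{Y_\Pi^\circ}V^{S'}\big(t/H_\Pi(y)\big)\
\nu^{S'}_{t/H_\Pi(y)}\big(\theta(\sigma(y)\,\cdot\,)\big)\,dy .
\end{equation}
The same identity for the constant function, together with
(\ref{eq_dom}), shows that
\begin{equation}
\label{eq_cS}
c_S=c_{S'}\int_{Y_\Pi^\circ}H_\Pi^{-a}dy .
\end{equation}

Order the set $\Pi$, and partition $Y_\Pi^\circ$ according to the first
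place $v$ at which $y_v\in\Sigma_{j,v}$. Let $\Omega_0$ be the set where
there is no such place. The other parts have the form
$\Sigma_{j,v}\times\Omega_v$, where $\Omega_v$ is a subset of the
product over $\Pi\setminus\{v\}$.

Consider one such part, and write $y=(y_v,y')$. The height $H_\Pi(y)$
does not depend on $y_v$. So in (\ref{eq_split}) we may replace
$\theta(\sigma(y)\,\cdot\,)$ on this part by its average over $y_v$,
which is $(A_v\theta)(\sigma(y')\,\cdot\,)$. By the induction hypothesis
for $S'$, for each fixed $y'$,
\[
\limsup_{t\to\infty}\big|\nu_t^{S'}\big((A_v\theta)(\sigma(y')\,\cdot\,)\big)\big|
\ \le\ \int_{[\bar M]}|A_v\theta|\ \le\ \varepsilon .
\]
On $\Omega_0$ we bound $\theta$ by $\|\theta\|_\infty$. Now divide
(\ref{eq_split}) by $f(t)$, and apply (\ref{eq_dom}) and (\ref{eq_cS}).
We obtain
\[
\limsup_{t\to\infty}|\nu_t^S(\theta)|
\ \le\ \varepsilon+\|\theta\|_\infty\prod_{v\in\Pi}(1-\mu_{j,v})
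\ \le\ \varepsilon\,(1+\|\theta\|_\infty).
\]
Since $\varepsilon$ is arbitrary, the induction is complete.
\qed

\section{Manin's conjecture for $X_w$}
\label{sec_manin}

We keep the big line bundle $L$ on $Z$ and its adelic metric. The
pull-back of a big line bundle on $X_w$ is big, so this covers all the
heights on $X_w$ to which the conjecture refers. Let
\[
\cN(t)=\#\{y\in Y(F):\ H(y)\le t\}.
\]

\begin{thm}
\label{thm_main}
1) There is a constant $c>0$ such that
\[
\cN(t)\ \sim\ c\,t^a(\log t)^{b-1}\qquad(t\to\infty).
\]

2) If $K_Z+aL$ is rigid, then $c$ is the constant $c_0$ in
(\ref{eq_c0}).

3) If, in addition, the metric is standard, then
\[
c=\frac{1}{a\,(b-1)!}\ \prod_{j\in J}\frac{\xi^*}{m_j\,\xi(2)}\
\prod_{j\notin J}\frac{\xi(am_j-\kappa_j+1)}{\xi(am_j-\kappa_j+2)} .
\]
\end{thm}

\pf For $u\in U(\A)$, let $\cN(t,u)$ be the number of $y\in Y(F)$ with
$H(uy)\le t$. This is a function on $[U]$. Let $\theta$ be a continuous
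function on $[U]$ that is left invariant under $U(\Ov)$ for almost all
$v$. Since $Y(F)=U(F)/Q(F)$, unfolding gives
\[
I_\theta(t):=\int_{[U]}\cN(t,u)\theta(u)\,du
=\int_{y\in Y(\A),\ H(y)\le t}\theta^Q(y)\,dy,
\]
where $\theta^Q(u\,o)=\int_{[Q]}\theta(ug)\,dg$. Define $\theta^M$ in
the same way, with $[M]$ in place of $[Q]$.

Taking $\theta=1$ gives $I_1(t)=V(t)$. By Lemma \ref{lem_dist} and the
compactness of $[U]$, there is a constant $C_1$ with
$V(t/C_1)\le\cN(t)\le V(C_1t)$. So $\cN(t)/f(t)$ lies between two
positive constants for large $t$.

We next show that $I_\theta(t)/f(t)$ converges. Take $S\supset S_0$ so
large that, outside $S$, the inclusion (\ref{eq_tau}) holds and $\theta$
is $U(\Ov)$-invariant. Let $y=(y_S,y^S)$ with $y^S\in Y^S$, and write
$y_S=u_S\,o$ with $u_S\in U(F_S)$. The factor $\tau(y^S)$ is absorbed by
$\theta$, so
\[
\theta^Q(y)=\int_{[Q]}\theta\big(u_S\,\sigma(y^S)\,g\big)\,dg .
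\]
Hence the contribution of $Y(F_S)\times Y^S$ to $I_\theta(t)$ is
\[
\int_{Y(F_S)}V^S\big(t/H_S(y_S)\big)\
\nu^S_{t/H_S(y_S)}\big(\theta(u_S\,\cdot\,)\big)\,dy_S .
\]
By Theorem \ref{thm_equi} and (\ref{eq_dom}), its quotient by $f(t)$
tends to
\[
c_S(\theta):=c_S\int_{Y(F_S)}H_S^{-a}\,\theta^M\,dy_S .
\]
The rest of the domain of integration has volume
$(c_0-c_S(1)+o(1))f(t)$. Therefore
\[
\limsup_{t\to\infty}\Big|\frac{I_\theta(t)}{f(t)}-c_S(\theta)\Big|
\ \le\ \|\theta\|_\infty\,\big(c_0-c_S(1)\big).
\]
By Proposition \ref{prop_vol}, the right side tends to $0$ as $S$ grows.
So $I_\theta(t)/f(t)$ has a limit $c(\theta)=\lim_Sc_S(\theta)$. In the
rigid case $M=U$, so $\theta^M$ is the mean of $\theta$ and
$c(\theta)=c_0\int\theta$.

Finally, let $\varepsilon>0$. Take $\theta\ge0$ of integral $1$,
supported so close to the identity coset that
\[
\cN(e^{-\varepsilon}t)\le I_\theta(t)\le\cN(e^{\varepsilon}t)
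\qquad\text{for all }t.
\]
This is possible by Lemma \ref{lem_dist}. It follows that
\[
e^{-a\varepsilon}c(\theta)\ \le\ \liminf\frac{\cN(t)}{f(t)}
\ \le\ \limsup\frac{\cN(t)}{f(t)}\ \le\ e^{a\varepsilon}c(\theta).
\]
Letting $\varepsilon\to0$ proves 1) and 2). For the standard metric,
Theorem \ref{thm_cor} and (\ref{eq_one}) give the
Gindikin--Karpelevich type product
\[
\int_{Y(\A)}H^{-s}dy=\prod_{j=1}^l
\frac{\xi(m_js-\kappa_j+1)}{\xi(m_js-\kappa_j+2)},
\]
and 3) follows.
\qed

If $\lambda$ is ample on $G/P$, then all the numbers
$m_j=\la\lambda,\beta_j^\vee\ra$ are positive, because $w$ is shortest
in its coset. So Theorem \ref{thm_main} contains the formula stated in
the Introduction. Summing over the finitely many cells of $X_w$ gives an
asymptotic formula for the closed Schubert variety as well.

\begin{cor}
\label{cor_peyre}
Let $X$ be the Bott--Samelson variety $Z$, or a smooth Schubert variety
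$X_w$. For any anticanonical height on $X$,
\[
\cN(t)\ \sim\ c\,t\,(\log t)^{\operatorname{rank}\operatorname{Pic}X-1},
\]
where $c$ is the constant predicted by Peyre \cite{pe}.
\end{cor}

\pf The pull-back of $-K_X$ to $Z$ is $\sum(\kappa_j+e_j)D_j$, where
$e_j>0$ if $D_j$ is exceptional over $X$ and $e_j=0$ otherwise. So
$a=1$, and the adjoint divisor is exceptional, hence rigid. The set $J$
indexes the prime divisors of $X\setminus Y$. These form a basis of
$\operatorname{Pic}X$ and span the effective cone.

Divide the Euler product for $\int H^{-s}dy$ by
$\prod_{j\in J}\zeta_F(\kappa_j(s-1)+1)$ and let $s\to1$. Then
(\ref{eq_c0}) becomes
\[
c=\frac1{(b-1)!\prod_{j\in J}\kappa_j}\cdot
\big(\operatorname{Res}_{s=1}\zeta_F\big)^b
\prod_v\lambda_v\int_{Y(F_v)}H_v^{-1}dy,
\]
where $\lambda_v=(1-1/q_v)^b$ at finite places and $\lambda_v=1$ at
infinity. The first factor is Peyre's effective cone constant. The
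second is the Tamagawa number of $X$. The Brauer group contributes
nothing, since $X$ is rational.
\qed

\begin{exam}
{\em Let $P=B$ and $\lambda=\rho$. Then $\kappa_j/m_j=1+1/m_j$, so $a=2$
and $J$ consists of the $j$ for which $\beta_j$ is simple. For every $G$
and every $w\ne1$ we get
\[
\cN(t)\sim c\,t^2(\log t)^{d(w)-1},
\]
where $d(w)$ is the number of right descents of $w$.}
\end{exam}

\begin{exam}
{\em As a check on the constant, take $F=\mathbb Q$ and the Schubert
divisor in the Grassmannian of planes in $4$-space, with the Euclidean
Pl\"ucker height. This is a quadric cone in $\mathbb P^4$. Here
$(\kappa_j)=(3,3,2)$ and $(m_j)=(1,1,1)$, and the adjoint divisor is the
exceptional divisor $D_3$. Since $\xi^*=1$, $\xi(2)=\pi/6$ and
$\xi(3)=\zeta(3)/2\pi$, Theorem \ref{thm_main} gives
\[
\cN(t)\sim\frac{4}{\zeta(3)}\,t^3\log t .
\]
One finds the same answer by hand, on writing a point of the cone as an
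integer together with a $2\times2$ integer matrix of rank one.}
\end{exam}

\begin{rem}
{\em The method gives no error term, and it does not continue the height
zeta function past its abscissa of convergence. In particular, the
conjecture of \cite{bc} on meromorphic continuation is not settled here.
When the adjoint divisor is not rigid, we have shown that $c$ exists and
is positive, but we have not put it in closed form.}
\end{rem}

\section{Appendix: Other varieties with an open unipotent orbit}
\label{sec_app}

Now let $U$ be any unipotent group over $F$. Let $Z$ be a smooth
projective geometrically integral $U$-variety of dimension $l\geq1$,
with an open orbit $Y=U/Q$. Assume that the $F$-irreducible components
$D_j$ of $Z\setminus Y$ are smooth divisors meeting transversally. Any
projective variety with an open $U$-orbit has an equivariant resolution
of this kind.

As before, the $D_j$ form a basis of the Picard group and span the
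effective cone. Let $\kappa_j$ be the order of the pole along $D_j$ of
the invariant volume form $dy$, so that $-K_Z=\sum\kappa_jD_j$. The
vector fields of $U$ are tangent to the $D_j$. Hence $-K_Z-\sum D_j$ is
effective, and $\kappa_j\ge1$.

Take a big line bundle $L=\sum m_jD_j$ with an adelic metric, and define
$a$, $J$, $b$ and $H$ as in Section \ref{sec_cor}. Choose $S_0$ so that
all the data have good reduction outside it. For $v\notin S_0$, let
$h_{j,v}$ be the inverse norm of the canonical section of
${\cal O}(D_j)$ in the integral model.

\begin{thm}
\label{thm_gen}
Parts 1) and 2) of Theorem \ref{thm_main} hold for $(Z,L)$.
\end{thm}

\pf Section \ref{sec_equi} and the proof of those two parts use Section
\ref{sec_cor} only through Lemma \ref{lem_dist} and Propositions
\ref{prop_vol} and \ref{prop_shell}. The proof of the lemma needs no
change. For the propositions, we replace the global coordinates $z_j$ by
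local equations of the $D_j$. The volume computation is the one in
\cite{ct1,ct2}.

Near a boundary point of $Z(F_v)$, take coordinates that include
equations $x_j$ for the divisors through the point. Then $H_v^{-s}dy$ is
comparable to $\prod|x_j|_v^{m_js-\kappa_j}dx$ for real $s$. So the
local integral converges when $m_j\re s>\kappa_j-1$ for all $j$. This
gives part 1) of Proposition \ref{prop_vol}.

Put $\omega_j=m_js-\kappa_j+1$. Let $D_I^\circ$ be the set of points
lying on exactly the divisors $D_j$ with $j\in I$. For $v\notin S_0$,
integration over residue discs gives Denef's formula
\[
\int_{Y(F_v)}H_v^{-s}dy=\sum_I\frac{\#D_I^\circ(\mathbb F_{q_v})}{q_v^{\,l}}
\prod_{j\in I}\frac{q_v-1}{q_v^{\omega_j}-1}.
\]
The term $I=\emptyset$ equals $1$, because $Y$ is an affine space. The
integral over $Y_v^\circ$ is the part of the sum with $I\subset J$.

Let $F_j$ be the algebraic closure of $F$ in the function field of
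$D_j$, and let $d_j(v)$ be the number of places of $F_j$ of degree one
over $v$. By the Lang--Weil estimate \cite{lw},
\[
\#D_{\{j\}}^\circ(\mathbb F_{q_v})=d_j(v)\,q_v^{l-1}+O(q_v^{l-3/2}),
\qquad \#D_I^\circ(\mathbb F_{q_v})=O(q_v^{l-|I|}).
\]
Thus, when all $\re\omega_j\ge7/8$, the local integral is
\[
1+\sum_jd_j(v)\,q_v^{-\omega_j}+O(q_v^{-5/4}).
\]
The same holds for $Y_v^\circ$, with the sum restricted to $J$. So the
two Mellin transforms in Proposition \ref{prop_vol} equal
$\prod_j\zeta_{F_j}(\omega_j)$ and $\prod_{j\in J}\zeta_{F_j}(\omega_j)$,
times functions that are holomorphic near $\re s\ge a$ and positive at
$s=a$. Delange's theorem gives part 2). For real $s$ near $a$, the terms
with $I\not\subset J$ are uniformly $O(q_v^{-1-\varepsilon})$ for some
$\varepsilon>0$, and this gives part 3).

For Proposition \ref{prop_shell}, let ${\cal P}_j$ be the set of large
places with $d_j(v)\ge1$. For these places $\mu_{j,v}\gg1/q_v$. The sum
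of the $1/q_v$ over ${\cal P}_j$ diverges, because $\zeta_{F_j}$ has a
pole at $1$.

The shell $\Sigma_{j,v}$ is a union of pieces of equal volume, one for
each point of $D_{\{j\}}^\circ(\mathbb F_{q_v})$. On each piece there
are coordinates $(x,z)$, uniform in $(\pv\setminus\pv^2)\times\pv^{l-1}$,
such that $x$ is an equation for $D_j$. A function $\phi$ with a pole
along $D_j$ has an expansion (\ref{eq_laurent}) there, in which the
$g_i$ are now integral power series. The value $g_0(z)$ is a unit unless
the residue point lies on a fixed closed subset of $D_j$ of smaller
dimension. This excludes a proportion $O(1/q_v)$ of the pieces. On each
remaining piece, the last paragraph of the proof of Proposition
\ref{prop_shell} applies word for word.
\qed

\begin{rem}
{\em With $Q$ trivial, Theorem \ref{thm_gen} covers the compactifications
of a unipotent group to which only the left translations extend. It also
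covers the Schubert varieties of Kac--Moody groups, each of which is the
closure of an orbit of a finite dimensional unipotent group.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{bm} V. Batyrev and Yu. Manin, Sur le nombre des points
rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques,
{\em Math. Ann.} {\bf 286} (1990).

\bibitem{bt} V. Batyrev and Yu. Tschinkel, Manin's conjecture for toric
varieties, {\em J. Algebraic Geom.} {\bf 7} (1998).

\bibitem{bk} M. Brion and S. Kumar, {\em Frobenius Splitting Methods in
Geometry and Representation Theory}, Birkh\"auser, 2005.

\bibitem{bc} D. Bump and Y. Choie, Schubert Eisenstein series,
{\em Amer. J. Math.} {\bf 136} (2014).

\bibitem{ct1} A. Chambert-Loir and Yu. Tschinkel, On the distribution of
points of bounded height on equivariant compactifications of vector
groups, {\em Invent. Math.} {\bf 148} (2002).

\bibitem{ct2} A. Chambert-Loir and Yu. Tschinkel, Igusa integrals and
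volume asymptotics in analytic and adelic geometry, {\em Confluentes
Math.} {\bf 2} (2010).

\bibitem{cg} Y. Choie and J. R. Getz, Schubert Eisenstein series and
Poisson summation for Schubert varieties, preprint (2021).

\bibitem{de} H. Delange, G\'en\'eralisation du th\'eor\`eme de Ikehara,
{\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 71} (1954).

\bibitem{drs} W. Duke, Z. Rudnick and P. Sarnak, Density of integer
points on affine homogeneous varieties, {\em Duke Math. J.} {\bf 71}
(1993).

\bibitem{em} A. Eskin and C. McMullen, Mixing, counting, and
equidistribution in Lie groups, {\em Duke Math. J.} {\bf 71} (1993).

\bibitem{fmt} J. Franke, Yu. Manin and Yu. Tschinkel, Rational points of
bounded height on Fano varieties, {\em Invent. Math.} {\bf 95} (1989).

\bibitem{fu} H. Furstenberg, Strict ergodicity and transformation of the
torus, {\em Amer. J. Math.} {\bf 83} (1961).

\bibitem{gmo} A. Gorodnik, F. Maucourant and H. Oh, Manin's and Peyre's
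conjectures on rational points and adelic mixing, {\em Ann. Sci. \'Ecole
Norm. Sup.} {\bf 41} (2008).

\bibitem{ka} I. K\'atai, A remark on a theorem of H. Daboussi,
{\em Acta Math. Hungar.} {\bf 47} (1986).

\bibitem{ki} A. A. Kirillov, Unitary representations of nilpotent Lie
groups, {\em Russian Math. Surveys} {\bf 17} (1962).

\bibitem{lw} S. Lang and A. Weil, Number of points of varieties in
finite fields, {\em Amer. J. Math.} {\bf 76} (1954).

\bibitem{lu} J.-H. Lu, Coordinates on Schubert cells, Kostant's harmonic
forms, and the Bruhat Poisson structure on $G/B$, {\em Transform.
Groups} {\bf 4} (1999).

\bibitem{pe} E. Peyre, Hauteurs et mesures de Tamagawa sur les
vari\'et\'es de Fano, {\em Duke Math. J.} {\bf 79} (1995).

\bibitem{ro} M. Rosenlicht, On quotient varieties and the affine
embedding of certain homogeneous spaces, {\em Trans. Amer. Math. Soc.}
{\bf 101} (1961).

\bibitem{st} J. Shalika and Yu. Tschinkel, Height zeta functions of
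equivariant compactifications of unipotent groups, {\em Comm. Pure Appl.
Math.} {\bf 69} (2016).

\bibitem{th} J. L. Thunder, Points of bounded height on Schubert
varieties, {\em Int. J. Number Theory}.

\end{thebibliography}

\end{document}
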